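# Spectral learning of neural networks from partial traces: arbitrary hidden directions and generic output weights

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of learning a one-hidden-layer ReLU network with $k$ units from noisy labels on Gaussian inputs in $\mathbb R^d$. The problem is hard in the worst case. The known polynomial-time algorithms require either a non-degenerate hidden layer or output weights that are all positive.

We show that both requirements can be dropped once the $k$ output weights are slightly perturbed. For every hidden layer with biases of size $O(\sqrt{\log (dk)})$, and for output weights of arbitrary signs perturbed by independent noise of magnitude $\sigma$, our algorithm runs in time $\mathrm{poly}(d,k,1/\sigma,1/\varepsilon)$. It outputs a network with $k+2$ units and $L^2$ error $\varepsilon$, and it recovers the hidden units up to sign. The hidden directions may be linearly dependent, arbitrarily close, or equal.

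The algorithm is spectral and works with moment tensors of polynomially large order. It compresses them by partial traces, a tool also used for compression by Hopkins, Schramm, Shi, and Steurer (STOC 2016). Two further ingredients replace positivity: a Wegner estimate for indefinite moment matrices, and a way of raising the order of the tensors that squares the current error.

## 1 Introduction

One-hidden-layer networks with Gaussian inputs are the basic test case for provable learning of neural networks. Polynomially many samples determine such a network up to small error, so the difficulty is computational. Correlational statistical query algorithms need time $d^{\Omega(k)}$, even without biases [DKKZ20]. With inverse-polynomial label noise, a polynomial-time learner for all networks would give a quantum algorithm for worst-case lattice problems [LZZ24].

Polynomial-time algorithms have avoided these lower bounds in two ways. The first is to assume that the hidden weight vectors, or their tensor powers of some constant order, are robustly linearly independent [JSA15, GLM18, BJW19, ATV21]. The second is to allow arbitrary hidden directions and assume that all output weights are positive. After a sequence of improvements [DKKZ20, DK20, DK25], the positive case was recently solved in fully polynomial time [DDWZ26, Zhe26].

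Neither approach handles a degenerate hidden layer together with mixed signs. Awasthi, Tang, and Vijayaraghavan [ATV21] describe the removal of assumptions on the weights as an open problem, and Li, Zadik, and Zampetakis [LZZ24] show that some assumption has to remain. This leaves the question of whether that assumption has to constrain the hidden directions or the signs.

We show that it need constrain neither. It is enough that the output weights are not tuned to super-polynomial precision.

We share the theme of compressing large matrices with the work of Hopkins, Schramm, Shi, and Steurer [HSSS16] on tensor decomposition and planted sparse vectors. They observed that a partial trace can shrink a large matrix built from high-degree information while preserving the signal in its spectrum. They used this to speed up sum-of-squares algorithms, working with tensors of constant order. We use partial traces to trim tensors whose order is polynomial in $d$ and $k$.

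### 1.1 ReLU networks with generic output weights

We work in the framework of smoothed analysis [ST04], with the bounded-density perturbations of Beier and Vöcking [BV06], and we perturb only the output layer. Call a random vector $w\in[-1,1]^k$ *$\sigma$-smooth* if its coordinates are independent and have densities bounded by $1/\sigma$. For example, an adversary may pick any point of $[-\frac12,\frac12]^k$, after which each coordinate receives independent uniform noise from $[-\frac\sigma2,\frac\sigma2]$. Write $[s]_+=\max(s,0)$.

**Problem 1.1** (Learning a ReLU network with dimension $d$, width $k$, bias bound $B$, smoothness $\sigma$, and accuracy $\varepsilon$). Fix arbitrary unit vectors $v_1,\dots,v_k\in\mathbb R^d$ and biases $b_1,\dots,b_k\in[-B,B]$. Then draw a $\sigma$-smooth vector $w$, and let
$$F(x)=\sum_{i=1}^k w_i\,[\langle v_i,x\rangle+b_i]_+ .$$
Given independent samples $(x,y)$ with $x\sim\mathcal N(0,\mathrm{Id}_d)$, $\mathbb E[y\mid x]=F(x)$, and $\mathrm{Var}(y\mid x)\le1$, find a function $\hat F$ with $\mathbb E\,(\hat F(x)-F(x))^2\le\varepsilon^2$.

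The units $(v,b)$ and $(-v,-b)$ differ by an affine function. We therefore compare units using the distance
$$\mathsf d\big((v,b),(v',b')\big)=\min_{s=\pm1}\|(v,b)-s(v',b')\| .$$

**Our results.** We give a polynomial-time algorithm that makes no assumption on the directions $v_i$ or on the signs of the $w_i$.

**Theorem 1.2** (Learning ReLU networks). *Let $\sigma,\varepsilon,\gamma\in(0,1)$. There is an algorithm that solves Problem 1.1 with probability at least $1-\gamma$ over $w$ and the samples. Its sample size and running time are*
$$\mathrm{poly}\big(d,\ k,\ 1/\sigma,\ 1/\varepsilon,\ 1/\gamma,\ e^{B^2}\big).$$
*The output $\hat F$ is a ReLU network with at most $k+2$ units. The algorithm also returns at most $k$ pairs $(\hat v_j,\hat b_j)$ whose Hausdorff distance from $\{(v_i,b_i)\}_{i\in[k]}$, measured in $\mathsf d$, is at most $\varepsilon$.*

Section 2 gives an overview of the proof, and Sections 4 and 5 give the details.

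The running time is polynomial whenever $B=O(\sqrt{\log(dk/\varepsilon)})$. In that range, every hidden layer is learned in polynomial time for all but an inverse-polynomial fraction of the weight vectors in $[-1,1]^k$.

The theorem has two limitations. First, the target is the perturbed network, so it does not subsume the worst-case results for positive weights. Second, we do not know whether the dependence on $B$ can be made polynomial. A unit whose bias exceeds a large multiple of $\sqrt{\log(k/\varepsilon)}$ in absolute value is nearly affine, but our analysis does not allow us to ignore it. For non-degenerate hidden layers, [ATV21] handles such units.

**Table 1.** Algorithms for one-hidden-layer ReLU networks with Gaussian inputs.

| Reference | Hidden directions | Output weights | Running time |
|---|---|---|---|
| Diakonikolas, Kane [DK24] | arbitrary (no biases) | arbitrary | $(dk/\varepsilon)^{O(k)}$ |
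| Awasthi, Tang, Vijayaraghavan [ATV21] | non-degenerate or perturbed | bounded away from $0$ | polynomial |
| Diakonikolas, Kane [DK20] | arbitrary (no biases) | positive | $\mathrm{poly}(d)\,(k/\varepsilon)^{O(\log^2k)}$ |
| Diakonikolas et al. [DDWZ26], Zheng [Zhe26] | arbitrary | positive | polynomial |
| this work | arbitrary (biases $O(\sqrt{\log (dk)})$) | any signs, perturbed | polynomial |

### 1.2 Networks with smooth activations

The main step of the algorithm applies to general sums of Lipschitz ridge functions (Theorem 4.2). As a second application we treat the hyperbolic tangent. Sigmoidal networks also have super-polynomial worst-case lower bounds for correlational queries [GGJ+20].

**Theorem 1.3** (Learning tanh networks). *In Problem 1.1, replace $F$ by $\sum_i w_i\tanh\langle v_i,x\rangle$. There is an algorithm with sample size and running time $\mathrm{poly}(d,k,1/\sigma,1/\varepsilon,1/\gamma)$ that, with probability at least $1-\gamma$, outputs an arithmetic circuit $\hat F$ with $\mathbb E\,(\hat F(x)-F(x))^2\le\varepsilon^2$.*

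The proof is in Section 6.

### 1.3 Related work

Li and Liu [LL22] introduced the idea of building the span of the tensors $v_i^{\otimes t}$ one order at a time, without writing the tensors down. Diakonikolas and Kane [DK25] developed it into a general method for nonnegative weights, which learns positive sums of ReLUs in time $\mathrm{poly}(d,k)\,2^{\mathrm{poly}(1/\varepsilon)}$. Our outer loop follows these two papers. From [ATV21] we take the Hermite expansion of a biased ReLU and the use of two consecutive orders, which guards against a vanishing coefficient.

For arbitrary signs and no perturbation, the algorithms of [CKM21, CDG+23, CN24, DK24] take time at least exponential in $k$. Smoothing does not always help. Under a cryptographic assumption, depth-three ReLU networks remain hard even when all their parameters are perturbed [DSV23].

Several of our tools come from physics and numerical analysis.

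- We store polynomials as tensor trains [Ose11]. Lemma 4.5 is a version of the trimming step of Landau, Vazirani, and Vidick [LVV15], and related arguments appear in [BBK+25].
- Lemma 4.6 is a form of Wegner's estimate [Weg81], proved by rank-one spectral averaging [SW86].
- The identity behind Lemma 4.3 parallels the formula for the tangent space of the tensor-train manifold [LOV15].
- The rounding step resembles the eigenvalue method for polynomial systems [MS95].
- The test for biases uses the fact that the second derivative of a ReLU network is supported on hyperplanes (see [OWSS20]).

The new point is that genericity and error squaring together make the recursion of [LL22, DK25] stable for signed weights over polynomially many rounds.

## 2 Techniques

**Background.** The order-$2t$ Hermite coefficient of $F$, flattened to a square matrix, has the form
$$A\Delta A^\top=\sum_i a_i\,(v_i^{\otimes t})(v_i^{\otimes t})^\top .$$
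Here $A$ has columns $v_i^{\otimes t}$, and $a_i$ is proportional to $w_i$. We want a $k$-dimensional space $W_t$ that nearly contains every $v_i^{\otimes t}$. When $t$ is a large polynomial, well-separated directions have nearly orthogonal tensor powers, and we can read the directions off $W_t$.

The matrix has $d^t$ rows, so we cannot estimate all of it. Instead we use the earlier spaces to form a small candidate space $S_t$, estimate the matrix on $S_t$, and keep its $k$ leading singular vectors. There are three obstacles to running this recursion for many rounds.

**Compressing subspaces with partial traces.** The first obstacle is that the description of $W_t$ grows in every round. We view a symmetric tensor of order $t$ as an array indexed by exponent vectors, that is, as an element of $(\mathbb R^{t+1})^{\otimes d}$. There is now one tensor factor for each coordinate of $\mathbb R^d$.

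Tracing out the last $d-j$ factors of the projector onto $W_t$ gives a matrix of trace at most $k$, which can have only a few large eigenvalues. The signal $v^{\otimes t}$ has rank at most $t+1$ across this cut. As a result, discarding the small eigenvalues barely affects it. One sweep over $j$ resets the description length to a fixed polynomial. In this representation we can also evaluate the associated Hermite polynomials exactly, which keeps the variance of our estimates polynomial at all orders.

**Generic weights in place of positivity.** The second obstacle is cancellation. If all $a_i$ are positive, then a vector nearly annihilated by $A\Delta A^\top$ is nearly orthogonal to every $v_i^{\otimes t}$ of non-negligible weight. With mixed signs this is false, and in the hard instances the whole matrix vanishes.

What we need is that the form $\Delta$ be non-degenerate on one subspace of $\mathbb R^k$, namely the span of the leading right singular vectors of $A$. This subspace depends only on the hidden layer. A Wegner estimate then gives inverse-polynomial non-degeneracy, however ill-conditioned $A$ is.

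**Squaring the error.** The third obstacle is that this argument loses a polynomial factor $K$ in each round, and we cannot afford a total loss of $K^T$ over $T$ rounds. We also cannot apply the Wegner estimate to the computed spaces, since they depend on $w$.

We resolve this by enlarging the candidate space. If $v^{\otimes s}$ is $\delta$-close to $W_s$ for all $s<t$, then a telescoping identity places $v^{\otimes t}$ within $2t\delta^2$ of a space spanned by polynomially many products of earlier basis vectors. A full round therefore turns error $\delta$ into error about $Kt\delta^2$, plus terms that we can make as small as we like. For a small enough inverse polynomial $\delta$, the error does not grow.

## 3 Preliminaries

**Conventions.** The norm $\|\cdot\|$ is the Euclidean norm for vectors and the spectral norm for matrices. We write $\Pi_S$ for the orthogonal projector onto $S$, and $\mathrm{dist}(u,S)=\|u-\Pi_Su\|$. The letter $Z$ denotes a standard Gaussian scalar, and $\varphi$ is its density. Running times count operations on real numbers, with eigendecomposition of a symmetric matrix treated as a polynomial-time primitive. We make no attempt to optimize exponents.

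**Polynomials and tensors.** Let $\mathcal P_t$ be the space of homogeneous polynomials of degree $t$ in $z=(z_1,\dots,z_d)$. We identify it with the space of symmetric tensors of order $t$, with the entrywise inner product. Under this identification $v^{\otimes t}$ is the polynomial $\langle v,z\rangle^t$, and the monomials $m_\alpha=\sqrt{t!/\alpha!}\,z^\alpha$ form an orthonormal basis. We have
$$\langle p,v^{\otimes t}\rangle=p(v),\qquad \|pq\|\le\|p\|\,\|q\| . \tag{3.1}$$
The inequality holds because $pq$ is the orthogonal projection of $p\otimes q$ onto the symmetric tensors. For spaces of polynomials $U$ and $W$, let $UW$ denote the span of all products $pq$ with $p\in U$ and $q\in W$.

**Hermite polynomials.** Let $h_n$ be the orthonormal Hermite polynomials. They satisfy
$$s\,h_n(s)=\sqrt{n+1}\,h_{n+1}(s)+\sqrt n\,h_{n-1}(s). \tag{3.2}$$
The linear map $\mathsf H\colon m_\alpha\mapsto\prod_jh_{\alpha_j}(x_j)$ embeds the spaces $\mathcal P_n$ isometrically as mutually orthogonal subspaces of $L^2(\mathcal N(0,\mathrm{Id}))$. For a unit vector $v$ it sends $v^{\otimes n}$ to $h_n(\langle v,x\rangle)$. Hence, for $p\in\mathcal P_n$ and square-integrable $f$,
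$$\mathbb E\big[f(\langle v,x\rangle)\,\mathsf Hp(x)\big]=\mathbb E[f(Z)h_n(Z)]\cdot p(v). \tag{3.3}$$
By (3.2), the function $x_j^2\,\mathsf Hm_\alpha$ equals $(2\alpha_j+1)\,\mathsf Hm_\alpha$ plus Hermite terms of degrees $n\pm2$. Summing over $j$ gives
$$\mathbb E\big[\|x\|^2\,\mathsf Hp(x)^2\big]=(2n+d)\,\|p\|^2 . \tag{3.4}$$

**Tensor trains.** A *train of width $r$* for a polynomial $p$ is a factorization $p(z)=A_1(z_1)\cdots A_d(z_d)$. Each $A_j(z_j)=\sum_aA_j[a]\,z_j^a$ is a matrix with at most $r$ rows and $r$ columns, $A_1$ is a row, and $A_d$ is a column. For $p\in\mathcal P_t$ we may discard the terms with $a>t$. The following standard operations take polynomial time.

- Linear combinations add widths (take direct sums of the factors), and products multiply widths (take Kronecker products).
- Multiplication by $z_j$ and differentiation in $z_j$ preserve the width.
- Extracting the homogeneous part of degree $t$ multiplies the width by at most $t+1$ (carry a counter for the degree).
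- If $p,p'\in\mathcal P_t$ have factors $A_j$ and $A_j'$, then
$$\langle p,p'\rangle=\frac1{t!}\prod_{j=1}^d\sum_a a!\,A_j[a]\otimes A'_j[a],\qquad \mathsf Hp(x)=\frac1{\sqrt{t!}}\prod_{j=1}^d\sum_a\sqrt{a!}\,h_a(x_j)\,A_j[a].$$

We always store a subspace as an orthonormal basis of trains. Its *width* is the largest width in that basis.

## 4 Tracking the hidden directions

This section works in a more general model. Let
$$F(x)=\sum_{i=1}^kw_i\,f_i(\langle v_i,x\rangle),$$
where the $v_i$ are unit vectors and the $f_i$ are $1$-Lipschitz with $|f_i(0)|\le B$. They are fixed before the $\sigma$-smooth vector $w$ is drawn. The samples are as in Problem 1.1.

Put $c_{i,n}=\mathbb E[f_i(Z)h_n(Z)]$. Then $\sum_{n\ge1}c_{i,n}^2=\mathrm{Var}\,f_i(Z)\le1$. We assume that, for known values $T$ and $\lambda>0$,
$$c_{i,2t}^2+c_{i,2t+1}^2\ge\lambda^2\qquad\text{for all } i\in[k],\ t\in[T]. \tag{4.1}$$

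For $p\in\mathcal P_n$, equation (3.3) gives
$$\Lambda(p):=\mathbb E[y\,\mathsf Hp(x)]=\sum_iw_i\,c_{i,n}\,p(v_i). \tag{4.2}$$
Since $\mathbb E[y^2\mid x]\le1+2k^2(B^2+\|x\|^2)$, equation (3.4) gives
$$\mathbb E\big[y^2\,\mathsf Hp(x)^2\big]\le\big(1+2k^2(B^2+2n+d)\big)\,\|p\|^2 . \tag{4.3}$$

Given a failure probability $\gamma$ and an accuracy $\delta$, we use parameters
$$L=\frac{4k\sqrt d}{\sigma\lambda},\qquad \mu=\frac{\gamma}{4\pi kLT},\qquad \delta\le\frac{\mu^2}{128\,T\sqrt k},\qquad \eta=\Big(\frac{\mu\delta}{32}\Big)^2 , \tag{4.4}$$
where we first decrease $\delta$ if the third condition fails. Note that $\mu\le1$.

> **Algorithm 4.1 (Subspace tracking).**
>
> *Input:* samples $(x,y)$. *Goal:* spaces $W_t\subseteq\mathcal P_t$ that nearly contain every $v_i^{\otimes t}$.
>
> Let $W_0=\mathcal P_0$. For $t=1,\dots,T$:
>
> 1. **Extend.** Compute an orthonormal basis $q_1,\dots,q_D$ of
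> $$S_t=\sum_{s=0}^{t-1}\mathcal P_1W_sW_{t-1-s}+\sum_{s=1}^{t-1}W_sW_{t-s}.$$
> 2. **Select.** With the convention $z_0=1$, define $D\times D$ matrices by $N_j[a,a']=\Lambda(z_j\,q_aq_{a'})$ for $0\le j\le d$, and let $N=[N_0|\cdots|N_d]$. Form the empirical estimate $\hat N$ from fresh samples. Let $U_t\subseteq S_t$ be spanned by the top $\min(k,D)$ eigenvectors of $\hat N\hat N^\top$.
> 3. **Trim.** Obtain $W_t$ from $U_t$ by the partial trace procedure of Lemma 4.5.

**Theorem 4.2.** *Assume (4.1). Algorithm 4.1 can be implemented with sample size and running time $\mathrm{poly}(d,k,B,T,1/\sigma,1/\lambda,1/\delta,1/\gamma)$. The spaces $W_t$ have dimension at most $k$, and with probability at least $1-\gamma$,*
$$\mathrm{dist}(v_i^{\otimes t},W_t)\le\delta\qquad\text{for all } i\in[k] \text{ and } 0\le t\le T .$$

The proof uses one lemma for each step. The first says that extension squares the error.

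**Lemma 4.3** (Extension). *Let $v$ be a unit vector with $\mathrm{dist}(v^{\otimes s},W_s)\le\delta$ for all $s<t$. Then $\mathrm{dist}(v^{\otimes t},S_t)\le2t\delta^2$.*

The second says that selection keeps the signal. It holds for all candidate spaces simultaneously, which matters because $S_t$ depends on $w$.

**Lemma 4.4** (Selection). *For each $t\in[T]$ there is an event $\mathcal E_t$, determined by $w$ and of probability at least $1-\gamma/(2T)$, on which the following holds. Let $S\subseteq\mathcal P_t$ be any subspace with $\mathrm{dist}(v_i^{\otimes t},S)\le2T\delta^2$ for all $i$. Let $U$ be the result of step 2 applied to $S$, using any $\hat N$ with $\|\hat N-N\|\le\eta$. Then $\mathrm{dist}(v_i^{\otimes t},U)\le\delta/2$ for all $i$.*

The third resets the width to a bound that does not depend on the width of the input.

**Lemma 4.5** (Trimming). *Given $U\subseteq\mathcal P_t$ of dimension at most $k$, we can compute $W\subseteq\mathcal P_t$ of dimension at most $k$ and width at most $16k^2d^2(t+1)^2/\delta^4$ such that, for every unit vector $v$,*
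$$\mathrm{dist}(v^{\otimes t},W)^2\le\mathrm{dist}(v^{\otimes t},U)^2+\delta^2/2 .$$
*The running time is polynomial in $d$, $k$, $t$, $1/\delta$, and the width of $U$.*

*Proof of Theorem 4.2.* We first bound the cost. By Lemma 4.5, every $W_s$ has dimension at most $k$ and width at most $r_0=16k^2d^2(T+1)^2/\delta^4$. So $S_t$ is spanned by at most $2Tdk^2$ trains of width at most $r_0^2$. The basis $q_a$, the products $z_jq_aq_{a'}$, and the basis of $U_t$ therefore have width bounded by one fixed polynomial in all rounds.

By (3.1), each $z_jq_aq_{a'}$ has norm at most $1$. By (4.3), using $n$ samples in a round gives
$$\mathbb E\,\|\hat N-N\|_F^2\le\frac{(d+1)D^2\big(1+2k^2(B^2+4T+2+d)\big)}{n},$$
conditionally on $w$ and on the earlier rounds. By Markov's inequality, a polynomial $n$ ensures $\|\hat N-N\|\le\eta$ except with probability $\gamma/(2T)$. Thus, with probability at least $1-\gamma$, all the estimates are accurate and all the events $\mathcal E_t$ occur.

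In that case we argue by induction on $t$. The claim is trivial for $t=0$. If it holds for all $s<t$, then Lemma 4.3 gives $\mathrm{dist}(v_i^{\otimes t},S_t)\le2T\delta^2$. Lemma 4.4 then gives $\mathrm{dist}(v_i^{\otimes t},U_t)\le\delta/2$. Finally, Lemma 4.5 gives $\mathrm{dist}(v_i^{\otimes t},W_t)^2\le\delta^2/4+\delta^2/2\le\delta^2$. ∎

### 4.1 Squaring the error: proof of Lemma 4.3

Let $\ell=\langle v,z\rangle$, and let $p_s=\Pi_{W_s}\ell^s$ for $s<t$. Then $p_0=1$ and $\|p_s-\ell^s\|\le\delta$. The sum in the following identity telescopes:
$$\ell^t=\ell\,p_{t-1}+\sum_{s=0}^{t-2}(\ell p_s-p_{s+1})\,\ell^{\,t-1-s}.$$
Replace each power of $\ell$ at the end of a summand by its approximation, and define
$$p=\ell\,p_{t-1}+\sum_{s=0}^{t-2}(\ell p_s-p_{s+1})\,p_{t-1-s}.$$
Every term of $p$ lies in $S_t$. Moreover,
$$\ell^t-p=\sum_{s=0}^{t-2}(\ell p_s-p_{s+1})\,(\ell^{\,t-1-s}-p_{t-1-s}).$$
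By (3.1), the first factor $\ell(p_s-\ell^s)+(\ell^{s+1}-p_{s+1})$ has norm at most $2\delta$. The second factor has norm at most $\delta$. Applying (3.1) again gives $\|\ell^t-p\|\le2t\delta^2$. ∎

### 4.2 Selection with mixed signs: proof of Lemma 4.4

We need the following form of Wegner's estimate, which is proved in Appendix A.

**Lemma 4.6.** *Let $V$ be a fixed $k\times r$ matrix with orthonormal columns. Let $\Delta$ be a $k\times k$ diagonal matrix whose diagonal entries are independent and have densities at most $L$. Then $V^\top\Delta V$ has an eigenvalue in $[-\mu,\mu]$ with probability at most $2\pi kL\mu$.*

**The event $\mathcal E_t$.** Let $n_i=(c_{i,2t},\,c_{i,2t+1}v_i)\in\mathbb R^{d+1}$, so that $\lambda\le\|n_i\|\le1$. For a standard Gaussian vector $G\in\mathbb R^{d+1}$,
$$\Pr\big[|\langle G,n_i\rangle|\le\|n_i\|/(2k)\big]\le0.4/k,\qquad \Pr\big[\|G\|>2\sqrt d\,\big]\le1/2 .$$
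By a union bound, there is a unit vector $g=(g_0,\dots,g_d)$ with $|\langle g,n_i\rangle|\ge\lambda/(4k\sqrt d)$ for all $i$. Fix such a vector, which does not depend on $w$, and put
$$\Delta=\mathrm{diag}\big(w_i\langle g,n_i\rangle\big)_{i\in[k]} .$$
Then $\|\Delta\|\le1$, and the diagonal entries are independent with densities at most $L$.

Let $A\colon\mathbb R^k\to\mathcal P_t$ have columns $v_i^{\otimes t}$. Let the columns of $V$ be an orthonormal eigenbasis for the eigenvalues of $A^\top A$ that are at least $\eta$. By this choice,
$$\|A(\mathrm{Id}-VV^\top)\|\le\sqrt\eta,\qquad \|Au\|\ge\sqrt\eta\,\|V^\top u\|\quad\text{for all }u\in\mathbb R^k. \tag{4.5}$$
Define $\mathcal E_t$ to be the event that $V^\top\Delta V$ has no eigenvalue in $[-\mu,\mu]$. The matrix $V$ does not depend on $w$. So Lemma 4.6 and (4.4) give $\Pr[\mathcal E_t]\ge1-\gamma/(2T)$. From now on we assume $\mathcal E_t$.

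**Discarded vectors are nearly annihilated.** Let $C$ be the $D\times k$ matrix with entries $q_a(v_i)$. It represents $\Pi_SA$ in the basis $(q_a)$. By (4.2),
$$N_j=C\,\mathrm{diag}\big(w_i\,n_i(j)\big)\,C^\top ,$$
where $n_i(0),\dots,n_i(d)$ are the coordinates of $n_i$. It follows that $N$ has rank at most $k$ and that $\sum_jg_jN_j=C\Delta C^\top$. By Weyl's inequality, all singular values of $\hat N$ after the $k$th are at most $\eta$.

Let $p$ be a unit vector in $S\cap U^\perp$, identified with its coordinates in the basis $(q_a)$. Then $\|\hat N^\top p\|\le\eta$, and so $\|N^\top p\|\le2\eta$. Put $u=A^\top p=C^\top p$. Since each $N_j$ is symmetric, Cauchy–Schwarz gives
$$\|\Pi_SA\Delta u\|=\Big\|\sum_jg_jN_jp\Big\|\le\|N^\top p\|\le2\eta .$$
The hypothesis on $S$ and (4.4) give
$$\|(\mathrm{Id}-\Pi_S)A\|\le2T\sqrt k\,\delta^2\le\frac{\mu^2\delta}{64}=\frac{\mu\sqrt\eta}2 .$$
Therefore
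$$\|A\Delta u\|\le2\eta+\tfrac12\mu\sqrt\eta\,\|u\|. \tag{4.6}$$

**Discarded vectors are nearly orthogonal to the signal.** Write $u=Vu_1+u_2$ with $V^\top u_2=0$. The first part of (4.5) gives $\|u_2\|\le\sqrt\eta$. The second part, together with $\mathcal E_t$, gives
$$\|A\Delta u\|\ge\sqrt\eta\,\big\|V^\top\Delta Vu_1+V^\top\Delta u_2\big\|\ge\sqrt\eta\,\big(\mu\|u_1\|-\sqrt\eta\big).$$
Comparing with (4.6), we get $\|u_1\|\le3\sqrt\eta/\mu+\|u\|/2$. Since $\|u\|\le\|u_1\|+\sqrt\eta$ and $\mu\le1$, it follows that
$$\|u\|\le8\sqrt\eta/\mu=\delta/4 .$$

The $i$th coordinate of $u$ is $\langle p,v_i^{\otimes t}\rangle$, and $p$ was an arbitrary unit vector in $S\cap U^\perp$. So the projection of $v_i^{\otimes t}$ onto $S\cap U^\perp$ has norm at most $\delta/4$. We conclude that $\mathrm{dist}(v_i^{\otimes t},U)\le\delta/4+2T\delta^2\le\delta/2$. ∎

### 4.3 Compression by partial traces: proof of Lemma 4.5

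Embed $\mathcal P_t$ isometrically in $E=(\mathbb R^{t+1})^{\otimes d}$ by $m_\alpha\mapsto e_{\alpha_1}\otimes\dots\otimes e_{\alpha_d}$. A train for $p$ expresses the coordinates of $p$ in $E$ as matrix products, after we rescale $A_j[a]$ by $\sqrt{a!}$ and the whole product by $1/\sqrt{t!}$.

The coordinates of $v^{\otimes t}$ are
$$\sqrt{t!}\cdot\mathbf 1[\alpha_1+\dots+\alpha_d=t]\cdot\prod_j\frac{v(j)^{\alpha_j}}{\sqrt{\alpha_j!}} .$$
Split this array according to the value of $\alpha_1+\dots+\alpha_j$. This shows that it has rank at most $t+1$ when viewed as a matrix between the first $j$ factors and the remaining ones.

**The procedure.** Let $\theta=\delta^4/(16d^2(t+1))$. Let $P_0$ be the matrix whose columns are the given orthonormal basis of $U$. For $j=1,\dots,d-1$, define
$$R_j=\mathrm{Tr}_{>j}\big(P_{j-1}P_{j-1}^\top\big),\qquad P_j=(Q_j\otimes\mathrm{Id})\,P_{j-1}.$$
Here $\mathrm{Tr}_{>j}$ is the partial trace over the last $d-j$ factors, and $Q_j$ projects onto the eigenvectors of $R_j$ with eigenvalue at least $\theta$. Let $W$ be the column span of $P'=\Pi_{\mathcal P_t}P_{d-1}$. All the matrices $P_j$ and $P'$ have spectral norm at most $1$ and at most $k$ columns.

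**The signal is preserved.** Let $u=v^{\otimes t}$, and fix $j$. Take a singular value decomposition $u=\sum_{l=1}^{t+1}s_l\,a_l\otimes b_l$ across the $j$th cut, so that $\sum_ls_l^2=1$. Put $a_l'=(\mathrm{Id}-Q_j)a_l$. Completing $b_l$ to an orthonormal basis shows that
$$\|P_{j-1}^\top(a'_l\otimes b_l)\|^2\le\langle a'_l,R_ja'_l\rangle\le\theta .$$
Hence
$$\|(P_{j-1}-P_j)^\top u\|=\Big\|\sum_ls_l\,P_{j-1}^\top(a_l'\otimes b_l)\Big\|\le\sqrt{(t+1)\theta}=\frac{\delta^2}{4d}.$$
Summing over $j$, and using $\|P'\|\le1$ and $u\in\mathcal P_t$, we get
$$\|\Pi_Wu\|\ge\|P'^\top u\|=\|P_{d-1}^\top u\|\ge\|P_0^\top u\|-\delta^2/4=\|\Pi_Uu\|-\delta^2/4 .$$
Both projections have norm at most $1$. So $\|\Pi_Wu\|^2\ge\|\Pi_Uu\|^2-\delta^2/2$, which is the claimed bound.

**Width and running time.** Since $\mathrm{Tr}\,R_j\le k$, the projector $Q_j$ has rank at most $k/\theta$. Let $Q_0$ be the identity on $\mathbb R$. Before step $j$ we hold an orthonormal basis $(\phi_l)$ of the range of $Q_{j-1}$, and we hold each column of $P_{j-1}$ in the form $\sum_l\phi_l\otimes\psi_l$. Each tail $\psi_l$ is a row vector times the last $d-j+1$ factors of the input train for that column.

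Slicing the tails along coordinate $j$ rewrites the column as $\sum_{l,a}(\phi_l\otimes e_a)\otimes\psi_{l,a}$. So $R_j$ is supported on the span of the vectors $\phi_l\otimes e_a$. In that basis it is the Gram matrix of the trains $\psi_{l,a}$, summed over the columns. We compute this matrix of polynomial size and diagonalize it.

The coefficients of the retained eigenvectors form the $j$th factor of the output trains. The same linear combinations of the $\psi_{l,a}$ are the new tails, and they again have the stated form. After step $d-1$, the tails form the last factor.

Thus the columns of $P_{d-1}$ have width at most $k/\theta$. Projecting onto $\mathcal P_t$ multiplies the width by at most $t+1$, and orthonormalizing multiplies it by at most $k$. ∎

## 5 Learning ReLU networks

We return to Problem 1.1. The algorithm finds a list of candidate directions, identifies the biases that belong to them, and fits the output layer by least squares. It uses the parameters
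$$r=\frac\varepsilon{6k},\qquad \beta=\frac{\sigma\gamma}{32k^2},\qquad \zeta=\frac{r\beta^2}{B+4},\qquad \xi=\frac{\beta\zeta}{16(B+3)} . \tag{5.1}$$

To test whether $F$ bends along a given hyperplane, we use the bump function $\chi(s)=[1-s^2/\zeta^2]_+^2$. For a unit vector $v$ and $|b|\le B$, define
$$K(v,b)=\mathbb E\left[y\cdot\frac{\chi''(\langle v,x\rangle+b)}{\varphi(\langle v,x\rangle)}\right].$$

> **Algorithm 5.1 (Learning a ReLU network).**
>
> *Input:* samples as in Problem 1.1. *Goal:* the hidden units and a hypothesis $\hat F$.
>
> 1. Run Algorithm 4.1 with accuracy $\delta_0=\xi^2/(128kd^3)$, degree $T=\lceil\delta_0^{-2}\rceil$, and failure probability $\gamma/4$.
> 2. Round $W_T$ to a list $\mathcal L$ of unit vectors using Lemma 5.3.
> 3. Form all candidates $(\pm\hat v,\hat b)$, where $\hat v\in\mathcal L$ and $\hat b$ ranges over a $\xi$-net of $[-B,B]$. Estimate $K$ at each candidate to within $k\beta$. Keep the candidates whose estimate has absolute value at least $2k\beta$.
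> 4. Among these, choose a maximal set $\{(\hat v_j,\hat b_j)\}$ with pairwise distances $\mathsf d>2r$.
> 5. Regress $y$ on the features $1,\,x_1,\dots,x_d$ and $[\langle\hat v_j,x\rangle+\hat b_j]_+$, over coefficient vectors of norm at most $k(B+2)$.

The first lemma verifies the assumption of Theorem 4.2. Its proof is in Appendix A.

**Lemma 5.2** (Hermite coefficients). *The functions $f_i(s)=[s+b_i]_+$ with $|b_i|\le B$ satisfy (4.1) with $\lambda=\varphi(B)/\sqrt{8T^3(1+B)}$.*

The second turns the subspace into a list of directions.

**Lemma 5.3** (Rounding). *Let $\xi\in(0,1)$, $\delta_0=\xi^2/(128kd^3)$, and $T\ge\delta_0^{-2}$. Given $W\subseteq\mathcal P_T$ of dimension at most $k$, we can compute in polynomial time a list $\mathcal L$ of at most $2k$ unit vectors with the following property. Every unit vector $v$ with $\mathrm{dist}(v^{\otimes T},W)\le\delta_0$ is within distance $\xi$ of $\hat v$ or $-\hat v$ for some $\hat v\in\mathcal L$.*

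The third shows that $K$ responds only to nearby units.

**Lemma 5.4** (Testing a unit). *We have $K(v,b)=\sum_iw_i\,\kappa_i(v,b)$, where the functions $\kappa_i\ge0$ do not depend on $w$ and satisfy the following.*

1. *$\kappa_i(v_i,b_i)=1$.*
2. *$|\kappa_i(v,b)-\kappa_i(v',b')|\le\frac{16}\zeta\big((B+2)\|v-v'\|+|b-b'|\big)$.*
3. *If $\kappa_i(v,b)\ge\beta$, then $\mathsf d((v,b),(v_i,b_i))\le(B+4)\zeta/\beta^2=r$.*

*Proof of Theorem 1.2.* The quantities $T$, $1/\delta_0$, $1/\lambda$, and the inverses of the parameters in (5.1) are all polynomial in $d,k,1/\sigma,1/\varepsilon,1/\gamma,e^{B^2}$. By Theorem 4.2 and Lemmas 5.2 and 5.3, steps 1 and 2 take polynomial time. Except with probability $\gamma/4$, each unit $(v_i,b_i)$ then has a candidate $(v,b)$ with $\|v-v_i\|\le\xi$ and $|b-b_i|\le\xi$.

*Recovery of the hidden layer.* By item 1 of Lemma 5.4, $K(v_i,b_i)$ equals $w_i$ plus a quantity independent of $w_i$. Hence
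$$|K(v_i,b_i)|\ge4k\beta\qquad\text{for all } i,$$
except with probability $k\cdot8k\beta/\sigma=\gamma/4$.

The test function in the definition of $K$ is bounded by $8/(\zeta^2\varphi(B+1))$, and $\mathbb E\,y^2\le1+k^2(B+1)^2$. By Chebyshev's inequality, polynomially many fresh samples make all the estimates in step 3 accurate, except with probability $\gamma/4$. Assume that none of these three failures occurs.

By item 2, the value of $K$ at the candidate next to $(v_i,b_i)$ differs from $K(v_i,b_i)$ by at most $16k(B+3)\xi/\zeta=k\beta$. Its estimate is therefore at least $2k\beta$ in absolute value, so this candidate is kept. It lies within distance $2\xi\le r$ of $(v_i,b_i)$.

Conversely, every kept candidate has $|K|\ge k\beta$, so $\kappa_i\ge\beta$ for some $i$. By item 3, it lies within distance $r$ of a true unit.

Two pairs chosen in step 4 cannot both lie within $r$ of the same true unit, so at most $k$ pairs are chosen. By maximality, every true unit lies within $3r$ of a chosen pair. The Hausdorff distance is thus at most $3r\le\varepsilon$.

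*Fitting the output layer.* For each $i$, choose $j$ and $s=\pm1$ with $\|(v_i,b_i)-s(\hat v_j,\hat b_j)\|\le3r$. Since $[\cdot]_+$ is $1$-Lipschitz, the $i$th unit is within $3r$ in $L^2$ of $[s(\langle\hat v_j,x\rangle+\hat b_j)]_+$. Since $[-a]_+=[a]_+-a$, the latter function is a combination of the features whose coefficient vector has norm at most $B+2$. So some feasible combination is within $3kr=\varepsilon/2$ of $F$.

Let $\Phi(x)$ be the vector of features. The squared $L^2$ error of $\langle\vartheta,\Phi\rangle$ is
$$\vartheta^\top\,\mathbb E[\Phi\Phi^\top]\,\vartheta-2\langle\vartheta,\mathbb E[y\Phi]\rangle+\mathbb E F^2 .$$
The entries of $\Phi\Phi^\top$ and $y\Phi$ have variance $\mathrm{poly}(k,B)$. So, except with probability $\gamma/4$, polynomially many fresh samples estimate the first two terms to within a total of $\varepsilon^2/4$, uniformly over feasible $\vartheta$. We minimize the empirical objective, which is convex, to within $\varepsilon^2/4$. The resulting squared error is at most $\varepsilon^2/4+2\cdot\varepsilon^2/4+\varepsilon^2/4=\varepsilon^2$.

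Finally, the affine part $a(x)$ of the hypothesis equals $[a(x)]_+-[-a(x)]_+$. Hence $\hat F$ has at most $k+2$ units. The total failure probability is at most $\gamma$. ∎

### 5.1 From a subspace to directions: proof of Lemma 5.3

For $1\le a\le b\le d$, consider the operator
$$X_{ab}=\frac1{2T}\,(z_a\partial_b+z_b\partial_a)$$
on $\mathcal P_T$. In tensor language, it applies the matrix $\frac12(e_ae_b^\top+e_be_a^\top)$ to one mode and averages over the $T$ modes. So it is symmetric and has norm at most $1$. Equivalently, $\langle p,X_{ab}\,p\rangle$ is the $(a,b)$ entry of the partial trace of $pp^\top$ over all modes but one. Let $Y_{ab}$ be the operator $\Pi_WX_{ab}$ restricted to $W$. It is a symmetric matrix of size at most $k$, which we can compute with the train operations of Section 3.

**Approximate common eigenvectors.** Let $v$ be as in the lemma. Put $\ell=\langle v,z\rangle$, $u=\ell^T$, and $\bar u=\Pi_Wu$. Then $7/8\le\|\bar u\|\le1$. We have
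$$X_{ab}\,u=\tfrac12\big(v(b)z_a+v(a)z_b\big)\,\ell^{T-1}=v(a)v(b)\,u+\langle v',z\rangle\,\ell^{T-1}$$
for some $v'\perp v$ with $\|v'\|\le1$. The last term is an average of $T$ orthogonal tensors of norm $\|v'\|$, so its norm is at most $T^{-1/2}\le\delta_0$. Since $\|u-\bar u\|\le\delta_0$, we get
$$\|Y_{ab}\,\bar u-v(a)v(b)\,\bar u\|\le2\delta_0 . \tag{5.2}$$

**Grouping the eigenvalues.** Let $\omega=\xi^2/(8kd)$. Sort the eigenvalues of $Y_{ab}$ and split them into groups at every gap larger than $2\omega$. Label each group by its smallest eigenvalue.

By (5.2), the component of $\bar u$ on eigenvalues farther than $\omega$ from $v(a)v(b)$ has norm at most $2\delta_0/\omega=1/(8d^2)$. So some eigenvalue is within $\omega$ of $v(a)v(b)$, and all such eigenvalues lie in one group. Call it the *correct* group. Its label is within $2k\omega$ of $v(a)v(b)$, and its spectral projector $Q$ satisfies
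$$\|Q\bar u-\bar u\|\le1/(8d^2). \tag{5.3}$$

**The search.** Order the pairs $(a,b)$. A *path* of length $j$ chooses one group for each of the first $j$ pairs. If these groups have projectors $Q_1,\dots,Q_j$, define the *weight* of the path to be $\|Q_j\cdots Q_1\|_F^2$.

The empty path has weight $\dim W\le k$, and the weights of the one-step extensions of a path sum to its own weight. So at most $2k$ paths of each length have weight at least $1/2$, and breadth-first search finds all of them in polynomial time. For each such path of full length, form the symmetric matrix $M$ of its labels and add a top unit eigenvector of $M$ to $\mathcal L$.

Now consider the path of correct groups. By (5.3) and telescoping, $\|Q_j\cdots Q_1\bar u-\bar u\|\le1/8$ for every $j$. Its weight is therefore at least $(3/4)^2>1/2$, and the search finds it. Its matrix satisfies $\|M-vv^\top\|\le2k\omega d=\xi^2/4$. For the top eigenvector $\hat v$,
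$$\langle\hat v,v\rangle^2\ge\hat v^\top M\hat v-\xi^2/4\ge v^\top Mv-\xi^2/4\ge1-\xi^2/2 .$$
Hence $\min_{s=\pm1}\|v-s\hat v\|^2=2-2|\langle\hat v,v\rangle|\le\xi^2$. ∎

### 5.2 Locating the biases: proof of Lemma 5.4

The function $\chi$ is even, is supported on $[-\zeta,\zeta]$, and takes values in $[0,1]$. Its derivative is Lipschitz, and $|\chi''|\le8/\zeta^2$, so $\int|\chi''|\le16/\zeta$.

Let $\rho=\langle v,v_i\rangle$ and $\tau=\sqrt{1-\rho^2}$. Conditioned on $\langle v,x\rangle=s-b$, the variable $\langle v_i,x\rangle$ is distributed as $\rho(s-b)+\tau Z$. Therefore $K=\sum_iw_i\kappa_i$, where
$$\kappa_i(v,b)=\int\chi''(s)\;\mathbb E\,\big[\rho(s-b)+\tau Z+b_i\big]_+\,ds . \tag{5.4}$$
This vanishes if $\rho=0$. Otherwise, integrating by parts twice gives
$$\kappa_i(v,b)=|\rho|\cdot\mathbb E\,\chi\Big(\frac{b_i-\rho b+\tau Z}{\rho}\Big). \tag{5.5}$$
Nonnegativity and item 1 follow from (5.5).

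For item 2, note that $\rho$ and $\tau$ are $1$-Lipschitz functions of $v$, since $\tau$ is the distance from $v$ to the line through $v_i$. On the support of $\chi''$ we have $|s-b|\le B+1$. So the expectation in (5.4) changes by at most $(B+2)\|v-v'\|+|b-b'|$, and item 2 follows.

For item 3, suppose $\kappa_i(v,b)\ge\beta$. Then (5.5) implies
$$\Pr\big[\,|b_i-\rho b+\tau Z|\le\zeta\,\big]\ge\beta .$$
If $\tau>0$, this probability is at most $\zeta/\tau$. So in all cases $\tau\le\zeta/\beta$. Since $\Pr[|Z|>1/\beta]<\beta$, we also get
$$|b_i-\rho b|\le\zeta+\tau/\beta\le2\zeta/\beta^2 .$$
Let $s$ be the sign of $\rho$. From $1-|\rho|\le\tau^2\le\tau$ we obtain $\|v_i-sv\|\le2\tau$ and $|b_i-sb|\le2\zeta/\beta^2+B\tau$. The sum of these two bounds is at most $(B+4)\zeta/\beta^2$. ∎

## 6 Learning tanh networks

For a smooth activation, the Hermite coefficients decay too fast for (4.1) to be useful at polynomial degree. For the same reason, a polylogarithmic degree already gives a good approximation.

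**Lemma 6.1.** *The Hermite coefficients $c_n$ of $\tanh$ vanish for even $n$. There are absolute constants $C_1,C_2,C_3>0$ such that $e^{-C_1\sqrt n}\le|c_n|\le C_2\,e^{-C_3\sqrt n}$ for all odd $n$.*

The proof is in Appendix A.

*Proof of Theorem 1.3.* By Lemma 6.1, some $T=O(\log^2(2k/\varepsilon))$ satisfies $k\,(\sum_{n>T}c_n^2)^{1/2}\le\varepsilon/3$. For this $T$, condition (4.1) holds with $\lambda=e^{-C_1\sqrt{2T+1}}$, and so $1/\lambda\le\mathrm{poly}(k/\varepsilon)$.

Run Algorithm 4.1 with accuracy $\delta=\varepsilon/(3kT)$ and failure probability $\gamma/2$. The degree-$t$ Hermite component of $F$ is $\mathsf H(c_t\sum_iw_iv_i^{\otimes t})$. By Theorem 4.2, it is within $k\delta$ of $\mathsf H(W_t)$. Hence $F$ is within $2\varepsilon/3$ of $\bigoplus_{t\le T}\mathsf H(W_t)$.

As $q$ ranges over the stored bases of $W_0,\dots,W_T$, the functions $\mathsf Hq$ form an orthonormal basis of this space. There are at most $k(T+1)$ of them, and the projection of $F$ onto their span is $\sum_q\Lambda(q)\,\mathsf Hq$. By (4.3), polynomially many fresh samples estimate the vector of coefficients $\Lambda(q)$ to within $\varepsilon/3$, except with probability $\gamma/2$. We output the estimated projection. The formula for $\mathsf Hq$ in Section 3 gives a circuit of polynomial size for it. ∎

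## A Additional preliminaries

### A.1 The Wegner estimate

*Proof of Lemma 4.6.* Let $r_1,\dots,r_k$ be the rows of $V$, written as column vectors, and let $a_1,\dots,a_k$ be the diagonal entries of $\Delta$. Then
$$J:=V^\top\Delta V=\sum_ja_j\,r_jr_j^\top,\qquad \sum_jr_jr_j^\top=\mathrm{Id}.$$
Let $R=(J-\mathrm i\mu)^{-1}$. The quantity $\mathrm{Im}\,\mathrm{Tr}\,R$ is the sum of $\mu/(\nu^2+\mu^2)$ over the eigenvalues $\nu$ of $J$. It is nonnegative, and it is at least $1/(2\mu)$ if some eigenvalue lies in $[-\mu,\mu]$. Also $\mathrm{Tr}\,R=\sum_jr_j^\top Rr_j$.

Fix $j$ with $r_j\ne0$, and condition on all entries other than $a_j$. Let $R_0$ be the value of $R$ at $a_j=0$, and let $\psi=r_j^\top R_0r_j$. Then $\mathrm{Im}\,\psi>0$, so $1/\psi=\alpha-\mathrm i\alpha'$ with $\alpha$ real and $\alpha'>0$. The Sherman–Morrison formula gives
$$\mathrm{Im}\;r_j^\top Rr_j=\mathrm{Im}\,\frac1{a_j+1/\psi}=\frac{\alpha'}{(a_j+\alpha)^2+\alpha'^2}.$$
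The integral of this expression over $a_j\in\mathbb R$ is $\pi$, so its expectation is at most $\pi L$. Hence $\mathbb E\,\mathrm{Im}\,\mathrm{Tr}\,R\le\pi kL$, and Markov's inequality completes the proof. ∎

### A.2 Hermite coefficients of activations

*Proof of Lemma 5.2.* For $n\ge2$ we have $h_n\varphi=(h_{n-2}\varphi)''/\sqrt{n(n-1)}$. Integrating by parts twice gives
$$c_{i,n}=\frac{h_{n-2}(-b_i)\,\varphi(b_i)}{\sqrt{n(n-1)}} .$$
We bound two consecutive Hermite polynomials from below using a form of the Christoffel–Darboux identity. For fixed $s$, write $h_n=h_n(s)$ and put
$$E_n=(n+1)(h_n^2+h_{n+1}^2)-\sqrt{n+1}\,s\,h_nh_{n+1}.$$
Then $E_0=1$. For $n\ge1$, substituting (3.2) for $s\,h_n$ gives
$$E_n=(n+1)h_n^2-\sqrt{n(n+1)}\,h_{n-1}h_{n+1},\qquad E_{n-1}=n\,h_n^2-\sqrt{n(n+1)}\,h_{n-1}h_{n+1}.$$
So $E_n=E_{n-1}+h_n^2$, and therefore
$$1\le E_n\le(n+1)(1+|s|)(h_n^2+h_{n+1}^2).$$
Taking $n=2t-2$ and $s=-b_i$, we conclude that
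$$c_{i,2t}^2+c_{i,2t+1}^2\ge\frac{\varphi(B)^2}{(2t+1)(2t)(2t-1)(1+B)}\ge\frac{\varphi(B)^2}{8T^3(1+B)} .$$
∎

*Proof of Lemma 6.1.* The even coefficients vanish because $\tanh$ is odd. Let $n$ be odd. We use the classical formulas
$$\tanh s=\int_0^\infty\frac{\sin(us)}{\sinh(\pi u/2)}\,du,\qquad \mathbb E[\sin(uZ)\,h_n(Z)]=(-1)^{(n-1)/2}\,\frac{u^ne^{-u^2/2}}{\sqrt{n!}} .$$
Together they give
$$|c_n|=\frac1{\sqrt{n!}}\int_0^\infty\frac{u^ne^{-u^2/2}}{\sinh(\pi u/2)}\,du .$$
Let $X_m$ be the norm of a standard Gaussian vector in $\mathbb R^m$. Its density is proportional to $u^{m-1}e^{-u^2/2}$, and $\sqrt{m-1}\le\mathbb EX_m\le\sqrt m$. For $a>0$ we have $2e^{-a}\le1/\sinh a\le2e^{-a/2}/a$.

For the lower bound, $\int_0^\infty u^ne^{-u^2/2}\,du=(n-1)!!\ge\sqrt{n!/n}$. By Jensen's inequality,
$$|c_n|\ge\frac2{\sqrt n}\,\mathbb E\,e^{-\pi X_{n+1}/2}\ge\frac2{\sqrt n}\,e^{-\pi\sqrt{n+1}/2}.$$
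For the upper bound, $\int_0^\infty u^{n-1}e^{-u^2/2}\,du=\sqrt{\pi/2}\,(n-2)!!\le\sqrt{\pi\,n!/2}$. By Gaussian concentration for the $1$-Lipschitz function $X_n$,
$$|c_n|\le2\,\mathbb E\,e^{-\pi X_n/4}\le2\,e^{\pi^2/32}\,e^{-\pi\sqrt{n-1}/4}.$$
∎
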